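\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbE}{{\mathbb{E}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbT}{{\mathbb{T}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cD}{{\mathcal{D}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\lb}{\label}
\newcommand{\f}{\frac}
\newcommand{\ol}{\overline}
\newcommand{\ti}{\widetilde}
\newcommand{\veps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
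\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{oq}[theorem]{Open Question}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title[Zeros of Quasiperiodic OP]
{Fine Structure of the Zeros of Quasiperiodic Orthogonal Polynomials:\\
Lattice Behavior at Positive Lyapunov Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract} We find the local distribution of the zeros of the orthogonal
polynomials of a one-frequency quasiperiodic Jacobi matrix at almost every energy
with positive Lyapunov exponent. For every irrational frequency and all Lipschitz
sampling functions, the zeros form, on the scale $1/n$, a finite union of rescaled
orbits of the rotation. For analytic potentials, the number of orbits is twice
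Avila's acceleration. For the supercritical almost Mathieu operator, we obtain an
explicit formula that does not depend on the coupling. Localization is neither
assumed nor used.
\end{abstract}

\maketitle

\section{Introduction} \lb{s1}

This paper is about the zeros of orthogonal polynomials with quasiperiodic recursion
coefficients, viewed on the scale of their mean spacing. Let $\bbT=\bbR/\bbZ$, let
$\alpha$ be irrational, and let $a,b\colon\bbT\to\bbR$ be Lipschitz with $a>0$.
These hypotheses are in force throughout. Fix $K>0$ with $K\geq 2\Lip(a)+\Lip(b)$.
For $\theta\in\bbT$, put
\begin{equation} \lb{1.1}
a_k=a(\theta+k\alpha) \qquad b_k=b(\theta+k\alpha)
\end{equation}
and define $J_\theta$ on $\ell^2(\bbZ)$ by
\begin{equation} \lb{1.2}
(J_\theta u)_k=a_ku_{k+1}+b_ku_k+a_{k-1}u_{k-1}
\end{equation}
Its restriction to $\{1,\dots,n\}$ is $J_{n;F}(\theta)$, and
$P_n(x;\theta)=\det(x-J_{n;F}(\theta))$ is the monic orthogonal polynomial with
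Jacobi parameters $\{a_k,b_k\}_{k=1}^\infty$. We record its zeros,
$x_j^{(n)}(\theta)$, near an energy $E$ in the measure
\begin{equation} \lb{1.3}
\Xi_n^\theta=\sum_{j=1}^n \delta_{n(x_j^{(n)}(\theta)-E)}
\end{equation}
We write $\nu$ for the density of states measure, $\kappa(E)=\nu((-\infty,E))$,
$\rho(E)=\kappa'(E)$, and $\gamma(E)$ for the Lyapunov exponent. The standard facts
about these objects are in \cite[Ch.~5]{Tes}. ``Almost every'' always refers to
Lebesgue measure, and $\mu(f)$ means $\int f\,d\mu$.

There is {\it clock behavior\/} at $E$ if, for each fixed $j\in\bbZ$, the $j$th gap
of $\Xi_n^\theta$, counted from $0$, tends to $1/\rho(E)$. There is {\it Poisson
behavior\/} if $\Xi_n^\theta$, with $\theta$ uniformly distributed, converges in law
to a Poisson process of constant positive intensity. Last and Simon \cite{LS} proved,
for all ergodic Jacobi matrices, that Poisson behavior at a point where $\rho$ is
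finite forces $\gamma>0$. They asked whether almost periodic parameters give clock
behavior a.e.\ on $\{\gamma=0\}$. By Kotani theory and the work of Avila--Last--Simon
\cite{ALS} (see also \cite{ELS}), they do:

\begin{theorem}[known] \lb{T1.1} For a.e.\ $E$ with $\gamma(E)=0$, there is clock
behavior at $E$ for a.e.\ $\theta$.
\end{theorem}

The other half of the energy axis, $\{\gamma>0\}$, is our subject. For independent
random potentials, one finds Poisson behavior there; see Molchanov \cite{Mol}, Minami
\cite{Min}, and, for Bernoulli potentials, Han \cite{Han}. Last and Simon
\cite[Sect.~11]{LS} observed that this fails for the almost Mathieu operator with a
Liouville frequency. As far as we know, what happens instead has not been determined
for quasiperiodic operators, even with a typical frequency. The closest results are
the separation bounds of Goldstein--Schlag \cite{GS08,GS11} and Binder--Voda
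\cite{BV}. For analytic coefficients, and outside small sets of frequencies and
energies, the latter bound the gaps below by $n^{-1}(\log n)^{-p}$.

To describe the answer, define, for $\varphi\in\bbT$ and $s\neq0$,
\begin{equation} \lb{1.4}
Q_n(\varphi,s)=\sum_{k=1}^n\,\sum_{p\in\bbZ}\delta_{sn(\varphi+k\alpha-p)}
\end{equation}
This is an orbit of length $n$ of the rotation, lifted to $\bbR$ and magnified to
have density $1/\abs{s}$. By the three gap theorem, its gaps take at most three
values. It is also the projection of the part of a planar lattice that lies in a
strip (see \cite{Mar,MS}), which explains the following name.

\begin{definition} There is {\it lattice behavior\/} at $E$ if there are an integer
$m\geq0$, nonzero reals $s_1,\dots,s_m$ (the {\it velocities}), and points
$\theta_{j,n}\in\bbT$ (the {\it phases}), none depending on $\theta$, so that for all
$f\in C_c(\bbR)$,
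\begin{equation} \lb{1.5}
\Xi_n^\theta(f)-\sum_{j=1}^m Q_n(\theta-\theta_{j,n},s_j)(f)\to0
\end{equation}
as $n\to\infty$, in measure with respect to $\theta$.
\end{definition}

Our main result is

\begin{theorem} \lb{T1.2} For a.e.\ $E$ with $\gamma(E)>0$, there is lattice behavior
at $E$. The velocities lie in $[-K,K]$, half of them are positive, half are negative,
and
\begin{equation} \lb{1.6}
\sum_{j=1}^m\f{1}{\abs{s_j}}=\rho(E)
\end{equation}
\end{theorem}

Theorems~\ref{T1.1} and \ref{T1.2} together describe the zeros at almost every energy,
for every irrational $\alpha$. The phases obey a sum rule, which reduces their number
by one:

\begin{theorem} \lb{T1.3} For a.e.\ $E$ with $\gamma(E)>0$ and $\rho(E)>0$, the phases
in Theorem~\ref{T1.2} can be chosen so that, for all $n$,
\begin{equation} \lb{1.7}
\sum_{j=1}^m\sgn(s_j)\,\theta_{j,n}=\kappa(E) \pmod 1
\end{equation}
\end{theorem}

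A common shift of the phases is a shift of $\theta$. So when $m=2$, the law of the
zeros is asymptotically determined by $\alpha$, $\kappa(E)$, $s_1$, and $s_2$.

Now let $a\equiv1$ and let $b$ be real analytic. Write $\gamma(E,\veps)$ for the
Lyapunov exponent of the potential $b(\,\cdot+i\veps)$. It is even and convex in
$\veps$. Avila \cite{Av} defined the {\it acceleration}
\begin{equation} \lb{1.8}
\omega(E)=\lim_{\veps\downarrow0}\,\f{\gamma(E,\veps)-\gamma(E)}{2\pi\veps}
\end{equation}
and proved that it is an integer which, when $\gamma(E)>0$, is nonzero exactly on the
spectrum. This integer can be read off from the zeros:

\begin{theorem} \lb{T1.4} If $a\equiv1$ and $b$ is real analytic, then $m=2\omega(E)$
for a.e.\ $E$ with $\gamma(E)>0$.
\end{theorem}

For the almost Mathieu operator, everything becomes explicit. Let
$\|x\|_\bbT=\dist(x,\bbZ)$.

\begin{corollary} \lb{C1.5} Let $a\equiv1$ and $b(\theta)=2\lambda\cos(2\pi\theta)$
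with $\abs{\lambda}>1$. For a.e.\ $E$ in the spectrum, there are $t_n\in\bbT$ so that
for all $f\in C_c(\bbR)$, in measure,
\begin{equation} \lb{1.9}
\begin{split}
\sum_{j=1}^n f\bigl(n\rho(E)&[x_j^{(n)}(\theta+t_n)-E]\bigr)\\
&-\sum_{k=1}^n f\bigl(n[2\|\theta+k\alpha\|_\bbT-\kappa(E)]\bigr)\to0
\end{split}
\end{equation}
The same holds for any even analytic $b$ at a.e.\ $E$ with $\gamma(E)>0$ and
$\omega(E)=1$.
\end{corollary}

Thus, after unfolding, the local statistics at every $\abs{\lambda}>1$ are those of the
diagonal matrix that one gets at $\lambda=\infty$. Here $\nu$ is absolutely continuous
\cite{AD}, so the energies covered carry the whole density of states.

\begin{corollary} \lb{C1.6} {\rm(a)} There is no energy with Poisson behavior.

{\rm(b)} For a.e.\ $E$ with $\rho(E)>0$, there is clock behavior at $E$ for a.e.\
$\theta$ if and only if $\gamma(E)=0$.
\end{corollary}

\begin{remarks} 1. Part (a) is elementary and does not need Theorem~\ref{T1.2}.

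2. The value $m=0$ occurs exactly when $\rho(E)=0$, for example, in gaps.

3. Our theorems say nothing about a singular part of $\nu$. When $m\geq4$, they do not
identify the phases beyond \eqref{1.7}.
\end{remarks}

There is a simple picture behind \eqref{1.5}. Suppose $E$ is an eigenvalue of
$J_{\theta_j}$ with a localized eigenvector, and that this eigenvalue has derivative
$s_j$ in the phase. Each time $\theta+k\alpha$ comes close to $\theta_j$, we expect a
zero near $E+s_j(\theta+k\alpha-\theta_j)$. Eigenvalues are parametrized in this way by
Sinai \cite{Sin} and Goldstein--Schlag \cite{GS11}. For the almost Mathieu operator on
$\bbZ$, under arithmetic conditions, duality labels the eigenvalues by the numbers that
appear in \eqref{1.9}; see \cite{AYZ,JK16}. But the picture cannot prove
Theorem~\ref{T1.2}: for very Liouville $\alpha$, no $J_\theta$ has any eigenvalue.

We replace the derivative of an eigenvalue by the time average, $S_\theta$, of
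$\partial_\theta J_\theta$. This operator always exists, and it commutes with
$J_\theta$. It is the analog, with $\partial_\theta$ in place of the position, of the
asymptotic velocity in the theory of ballistic motion \cite{AK,GK}. Following
Killip--Nakano \cite{KN}, we also keep track of position in the box. This gives a
measure in three variables: position, energy, and velocity. A change of $\theta$ by
$q\alpha$ translates the position. A change of $\theta$ by $y/n$ translates the energy
by $y$ times the velocity. When $q\alpha=y/n$ mod $1$, the two changes are the same, so
the measure is doubly periodic. Positivity of $\gamma$ enters in showing that it has
integer masses. It is then a finite union of lattices.

In Section~\ref{s2}, we prove a priori bounds and Corollary~\ref{C1.6}(a). In
Section~\ref{s3}, we pass from $J_{n;F}$ to the whole-line operator. Section~\ref{s4}
develops first-order perturbation theory with $S$. Theorems~\ref{T1.2}, \ref{T1.3}, and
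\ref{T1.4} are proven in Sections~\ref{s5}, \ref{s6}, and \ref{s7}. Section~\ref{s8} has
the remaining corollaries, examples, a universal limit law for typical $\alpha$, and
questions. An appendix collects the facts we need about covariant operators.

\section{A Priori Bounds on the Counting Function} \lb{s2}

Let $N_n(\theta,E)$ be the number of zeros of $P_n(\,\cdot\,;\theta)$ below $E$. Here we
show that it hardly depends on $\theta$ when $n$ is a good denominator for $\alpha$. An
almost invariance of the same kind is used in \cite{JK19} for monotone potentials.

Removing or inserting one bond is a perturbation with one positive and one negative
eigenvalue, so it changes a counting function by at most $1$. Cutting a long box into
boxes of length $n$, and using that $\nu$ has no atoms, we get
\begin{equation} \lb{2.1}
\biggl|\int N_n(\theta,E)\,d\theta-n\kappa(E)\biggr|\leq1
\end{equation}

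\begin{proposition} \lb{P2.1} Let $p$ and $q\geq3$ be coprime, with
$\abs{q\alpha-p}\leq c/q$. Put $C=(2c+1)K$. Then for all $\theta$, $\theta'$, and $E$,
\begin{gather}
N_q(\theta,E)\leq N_q(\theta',E+C/q)+2 \lb{2.2}\\
q\kappa(E-C/q)-3\leq N_q(\theta,E)\leq q\kappa(E+C/q)+3 \lb{2.3}
\end{gather}
\end{proposition}

\begin{proof} Replacing $\alpha$ by $p/q$ changes $J_{q;F}(\theta)$ by at most $Kc/q$ in
norm. Next insert the bond $a_q$ between the sites $q$ and $1$. The spectrum of the
resulting periodic matrix is unchanged under $\theta\to\theta+p/q$, and so under
$\theta\to\theta+1/q$. Thus, passing from $\theta$ to $\theta'$ moves its eigenvalues by
at most $K/q$. Undoing the first two steps at $\theta'$ gives \eqref{2.2}. Integrating
\eqref{2.2} in either variable and using \eqref{2.1} gives \eqref{2.3}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1.6}{\rm(a)}] Let $n$ be a continued fraction
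denominator of $\alpha$, so that $c=1$. By \eqref{2.2}, for all $\theta,\theta'$,
\[
\Xi_n^\theta([0,1))\leq\Xi_n^{\theta'}([-3K,3K+1))+4
\]
Under Poisson behavior, for large $n$, the left side is at least $5$ for some $\theta$
and the right side is $4$ for some $\theta'$.
\end{proof}

\section{Removing the Boundary} \lb{s3}

In this section, we show that when $\gamma(E)>0$, the zeros are counted by the spectral
measures of $J_\theta$. Let
$G_\theta(k,l;z)=\langle\delta_k,(J_\theta-z)^{-1}\delta_l\rangle$. We need two
conditions on $E$:
\begin{enumerate}
\item[(E1)] $\kappa$ has a finite derivative at $E$.
\item[(E2)] For a.e.\ $\theta$, $G_\theta(0,0;z)$ has a nontangential limit at $E$ that
is real and nonzero.
\end{enumerate}
Both hold for a.e.\ $E$ with $\gamma(E)>0$. Indeed, a Herglotz function has finite
nonzero nontangential limits a.e. By the Ishii--Pastur theorem, for a.e.\ $\theta$,
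$J_\theta$ has no a.c.\ spectrum in $\{\gamma>0\}$, so the limits are real a.e.\ on that
set. Now use Fubini's theorem. Note also that (E1) implies
\begin{equation} \lb{3.1}
\nu([E-r,E+r])\leq Cr \qquad\text{for all } r>0
\end{equation}

For an interval $I\subset\bbZ$, let $\Xi_{n,I}^\theta$ be the counting measure for the
eigenvalues of the restriction of $n(J_\theta-E)$ to $I$.

\begin{proposition} \lb{P3.1} Suppose {\rm(E1)} and {\rm(E2)} hold and
$\abs{I_n}/n\to t\in(0,\infty)$. Then for $f\in C_c(\bbR)$, in measure,
\begin{equation} \lb{3.2}
\Xi_{n,I_n}^\theta(f)-\sum_{k\in I_n}\langle\delta_k,f(n(J_\theta-E))\delta_k\rangle\to0
\end{equation}
\end{proposition}

\begin{proof} Shifting $\theta$, we can take $I_n=\{1,\dots,L\}$. We begin with
$f(e)=(e-\zeta)^{-1}$, $\Ima\zeta>0$. Let $z=E+\zeta/n$ and $G=(J_\theta-z)^{-1}$. By
(E2) and stationarity,
\begin{equation} \lb{3.3}
\veps_n\equiv\f{\|G\delta_0\|^2+\|G\delta_{L+1}\|^2}{n}
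=\f{\Ima G(0,0)+\Ima G(L+1,L+1)}{\Ima\zeta}\to0
\end{equation}
in measure. Writing $G$ in terms of the two Weyl solutions, one has for $0\leq k\leq L$,
\[
\abs{G(0,L+1)}=a_k\abs{G(k+1,0)G(k,L+1)-G(k,0)G(k+1,L+1)}
\]
Averaging over $k$ gives $\abs{G(0,L+1)}\leq C\veps_n$. So, by (E2) again, the
$2\times2$ matrix $G_{\partial\partial}$, where $\partial=\{0,L+1\}$, has an inverse that
is bounded in probability. By the Schur complement formula, for $k\in I_n$,
\[
(J_{L;F}-z)^{-1}(k,k)=G(k,k)-G_{k\partial}\,G_{\partial\partial}^{-1}\,G_{\partial k}
\]
Thus, the left side of \eqref{3.2} is at most $\veps_n\|G_{\partial\partial}^{-1}\|$ in
absolute value, and \eqref{3.2} holds for this $f$.

For $f(e)=(1+e^2)^{-1}$, the sum in \eqref{3.2} has bounded mean by \eqref{3.1}, so both
terms in \eqref{3.2} are bounded in probability. The functions
$(1+e^2)\Ima(e-\zeta)^{-1}$ are the Poisson kernels of $\bbR\cup\{\infty\}$, and they span
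a dense set of continuous functions there. So any $f\in C_c(\bbR)$ is approximated in the
norm $\sup\,(1+e^2)\abs{f(e)}$ by functions for which \eqref{3.2} holds.
\end{proof}

\section{The Velocity Operator and First-Order Perturbation Theory} \lb{s4}

Our aim now is to find how the spectrum near $E$ moves when $\theta$ moves by $O(1/n)$.
Nothing in this section needs $\gamma>0$. We use the algebra $\cA$ of covariant families
$A=\{A_\theta\}$, its trace $\tau$, the norm $\|A\|_2=\tau(A^*A)^{1/2}$, the dense
subalgebra $\cA_0$, and the translates $A^h_\theta=A_{\theta+h}$; see the Appendix.

Let $J'\in\cA$ have as entries the $\theta$-derivatives of the entries of $J$. They exist
a.e., and $\|J'\|\leq K$. Put
\[
S_t=\f1t\int_0^t e^{irJ}J'e^{-irJ}\,dr \qquad
A_t=-\f{i}{t}\int_0^t rS_r\,dr
\]
By the mean ergodic theorem, $S_t$ converges in $\|\cdot\|_2$ as $t\to\infty$. The limit,
$S\in\cA$, is self-adjoint, with $\|S\|\leq K$ and $[J,S]=0$. Setting $S_\theta=0$ on an
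invariant null set, we can suppose this is so for every $\theta$. Direct calculation gives
\begin{gather}
J'=S_t+[J,A_t] \lb{4.1}\\
\tau(J'B)=\tau(S_tB)=\tau(SB) \qquad\text{if } [J,B]=0 \lb{4.2}
\end{gather}

To control difference quotients, put
\[
v_r(\theta)=\sum_{c\in\{a,b\}}\ \sup_{0<\abs{h}\leq r}\,
\biggl|\f{c(\theta+h)-c(\theta)}{h}-c'(\theta)\biggr|
\]
and let $V_r\in\cA$ be diagonal with entries
$v_r(\theta+k\alpha)+v_r(\theta+(k-1)\alpha)$. By dominated convergence, $\|V_r\|_2\to0$
as $r\downarrow0$. Treating the three diagonals separately, for $B\in\cA$ and
$0<\abs{h}\leq r$,
\begin{equation} \lb{4.3}
\|(h^{-1}(J^h-J)-J')B\|_2\leq3\|V_rB\|_2
\end{equation}

To work at a fixed energy, we use the seminorm
\begin{equation} \lb{4.4}
\|A\|_E=\limsup_{r\downarrow0}\,r^{1/2}\|A(J-E-ir)^{-1}\|_2
\end{equation}

\begin{lemma} \lb{L4.1} Almost every $E$ obeys {\rm(E1)} and the following:
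\begin{enumerate}
\item[{\rm(E3)}] There is a measure $\sigma_E$ on $[-K,K]$, with total mass $\rho(E)$ and
$\int s\,d\sigma_E(s)=0$, so that
\begin{equation} \lb{4.5}
\lim_{r\downarrow0}\,\f1r\,\tau\biggl(F\biggl(\f{J-E}{r},S\biggr)\biggr)
=\iint F(e,s)\,de\,d\sigma_E(s)
\end{equation}
for every Borel function $F$ with $\abs{F(e,s)}\leq C(1+e^2)^{-1}$ that is continuous at
each point of $\bbR\times\supp\sigma_E$.
\item[{\rm(E4)}] $\inf_t\|S_t-S\|_E=\inf_r\|V_r\|_E=\inf_{B\in\cA_0}\|S-B\|_E=0$.
\end{enumerate}
\end{lemma}

\begin{proof} The functions $\kappa_j(x)=\tau(\chi_{(-\infty,x)}(J)S^j)$, $j\geq0$, have
bounded variation, and $\kappa_0=\kappa$. Let all of them be differentiable at $E$. For
$F=f(e)s^j$ with $f\in C_c^1$, an integration by parts shows that the limit in \eqref{4.5}
is $\kappa_j'(E)\int f\,de$. The left side of \eqref{4.5} is integration against a positive
measure, locally bounded by \eqref{3.1}. So these measures converge vaguely to
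$de\,d\sigma_E$, where $\sigma_E$ has moments $\kappa_j'(E)$. The tails are controlled by
\eqref{3.1}, and this proves \eqref{4.5}. Since $\langle\delta_0,J_\theta^{j+1}\delta_0\rangle$
is Lipschitz and periodic, its derivative has mean zero, that is, $\tau(J^jJ')=0$. By
\eqref{4.2}, $\tau(J^jS)=0$ for all $j$, so $\kappa_1\equiv0$ and $\int s\,d\sigma_E=0$.

The quantity $r\|A(J-E-ir)^{-1}\|_2^2$ is $\pi$ times the Poisson integral of the measure
$\Omega\mapsto\|A\chi_\Omega(J)\|_2^2$. By Fatou's theorem on boundary values,
$\int\|A\|_E^2\,dE\leq\pi\|A\|_2^2$. Hence, $\sum_l\|A^{(l)}\|_2^2<\infty$ implies
$\|A^{(l)}\|_E\to0$ for a.e.\ $E$. This gives (E4).
\end{proof}

Write $H=n(J-E)$, leaving $n$ implicit. The next theorem says that moving $\theta$ by $y/n$
adds $yS$ to $H$ and leaves $S$ alone.

\begin{theorem} \lb{T4.2} Suppose {\rm(E1)} and {\rm(E4)} hold. For
$F\in C_c(\bbR\times[-K,K])$, uniformly for $y$ in bounded sets,
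\begin{equation} \lb{4.6}
\int\bigl|\langle\delta_0,[F(H^{y/n},S^{y/n})-F(H+yS,S)]_\theta\,\delta_0\rangle\bigr|\,d\theta
=o(n^{-1})
\end{equation}
\end{theorem}

\begin{proof} A tilde denotes translation by $h=y/n\neq0$. Then $\ti H=H+yD$, where
$D=h^{-1}(J^h-J)$ has $\|D\|\leq K$. For $\zeta=\pm i$, let
\[
R=(H-\zeta)^{-1} \qquad \ti R=(\ti H-\zeta)^{-1} \qquad R_y=(H+yS-\zeta)^{-1}
\]
All three have norm at most $1$. Since $R_y=R(1-ySR_y)$ and
$\|\ti A\ti R\|_2=\|AR\|_2$, for each $A\in\cA$,
\begin{equation} \lb{4.7}
\limsup_{n\to\infty}\,\sup_y\,n^{1/2}\bigl(\|AR_y\|_2+\|\ti A\ti R\|_2\bigr)\leq C\|A\|_E
\end{equation}
By \eqref{3.1}, $\|1\|_E<\infty$, so $\|R_y\|_2$ and $\|\ti R\|_2$ are $O(n^{-1/2})$. Call a
bounded function $F$ {\it good\/} if, uniformly for bounded $y$,
\[
\|F(\ti H,\ti S)-F(H+yS,S)\|_2=o(n^{-1/2})
\]

We first show that $(e-\zeta)^{-1}$ is good. By the resolvent identity and \eqref{4.1},
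\begin{equation} \lb{4.8}
R_y-\ti R=y\ti R\bigl\{(D-J')+(S_t-S)+[J,A_t]\bigr\}R_y
\end{equation}
In the last term, write
\[
n[J,A_t]=(\ti H-\zeta)A_t-A_t(H+yS-\zeta)-y(DA_t-A_tS)
\]
which gives
\[
n\ti R[J,A_t]R_y=A_tR_y-\ti RA_t-y\ti R(DA_t-A_tS)R_y
\]
So for fixed $t$, that term is $O(n^{-3/2})$ in $\|\cdot\|_2$. By \eqref{4.3} and
\eqref{4.7}, for all $r$ and $t$,
\[
\limsup_{n\to\infty}\,\sup_y\,n^{1/2}\|R_y-\ti R\|_2\leq C(\|V_r\|_E+\|S_t-S\|_E)
\]
By (E4), the left side is zero.

Next, $s(e-\zeta)^{-1}$ is good. For if $B\in\cA_0$, then
\[
\ti S\ti R-SR_y=(\ti S-\ti B)\ti R+(\ti B-B)\ti R+B(\ti R-R_y)+(B-S)R_y
\]
The two middle terms are $o(n^{-1/2})$ in $\|\cdot\|_2$, by $\|\ti B-B\|\to0$ and the first
step. The outer terms are handled by \eqref{4.7} and (E4).

Sums and products of good functions are good. So by the Stone--Weierstrass theorem, good
functions are dense in $C_0(\bbR\times[-K,K])$. If $F\in C_c$, approximate $(e-i)F$ within
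$\delta$ by a good $F_1$. Then $(e-i)^{-1}F_1$ is good, and by \eqref{4.7}, replacing $F$ by
it costs at most $C\delta n^{-1/2}$. Thus, every $F\in C_c$ is good.

Finally, write $F=FF_2$ with $F_2\in C_c$. Evaluated at either pair of operators, both factors
are $O(n^{-1/2})$ in $\|\cdot\|_2$, and both are good. So \eqref{4.6} follows from \eqref{A.2}.
\end{proof}

\begin{remark} For $F$ supported in a fixed compact set, the left side of \eqref{4.6} is at
most $C\|F\|_\infty/n$, by \eqref{3.1}. So \eqref{4.6} holds uniformly over any family of such
$F$ that is compact in the uniform norm.
\end{remark}

\section{Lattice Behavior} \lb{s5}

We can now prove Theorem~\ref{T1.2}. Fix $E$ obeying (E1)--(E4). Let
$X=\bbR\times\bbR\times[-K,K]$, with coordinates $(x,e,s)$, and define a measure on $X$ by
\begin{equation} \lb{5.1}
M_n^\theta(F)=\sum_{k\in\bbZ}\,\langle\delta_k,F(k/n,\,n(J_\theta-E),\,S_\theta)\delta_k\rangle
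\end{equation}
A bar denotes the $(x,e)$ marginal of a measure on $X$. A {\it point measure\/} is a locally
finite sum of unit masses, with repetitions allowed. The set, $\cP$, of point measures on
$\bbR^2$ is vaguely closed. We metrize vague convergence on $X$ by
\[
d(M,M')=\sum_i2^{-i}\min(1,\abs{M(F_i)-M'(F_i)})
\]
where $F_i\in C_c(X)$ and each $F\in C_c(X)$ is a uniform limit of $F_i$'s supported in one
compact set. We do the same on $\bbR^2$.

A vector $w=(u,y)\in\bbR^2$ acts on $X$, and so on measures, by
\[
T_w(x,e,s)=(x+u,\,e+sy,\,s)
\]
Put $[w]=(\lfloor nu\rfloor/n,y)$ and
\begin{equation} \lb{5.2}
\begin{gathered}
\pi_n(w)=\f{y}{n}-\lfloor nu\rfloor\alpha\in\bbT\\
\Lambda_n=\{(q/n,\,n(q\alpha-p))\mid q,p\in\bbZ\}
\end{gathered}
\end{equation}
$\Lambda_n$ is a lattice of covolume $1$, and $\pi_n$ is $\Lambda_n$-periodic. One fundamental
domain is $[0,1/n)\times[0,n)$, where $\pi_n=y/n$. So $\pi_n$ takes Lebesgue measure on any
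fundamental domain to Lebesgue measure on $\bbT$. Our model for $M_n^\theta$ is built from
\begin{equation} \lb{5.3}
\widehat Q_n(\varphi,s)=\sum_{(u,y)\in\Lambda_n+(0,n\varphi)}\delta_{(u,sy,s)}
\end{equation}
The $e$ marginal of its restriction to $0<x\leq1$ is $Q_n(\varphi,s)$. If $\varphi=\pi_n(w)$,
the sum in \eqref{5.3} is over $\Lambda_n+[w]$. Also,
\begin{equation} \lb{5.4}
\int\widehat Q_n(\varphi,s)(F)\,d\varphi=\f{1}{n\abs{s}}\sum_k\int F(k/n,e,s)\,de
\end{equation}

\begin{lemma} \lb{L5.1} Let $F\in C_c(X)$. As $n\to\infty$,
\begin{enumerate}
\item[{\rm(a)}] $\int M_n^\theta(F)\,d\theta\to\int F\,dx\,de\,d\sigma_E(s)$.
\item[{\rm(b)}] $\int\abs{M_n^{\theta+\pi_n(w)}(F)-M_n^\theta(F\circ T_w)}\,d\theta\to0$,
uniformly for bounded $w$.
\item[{\rm(c)}] $\int\dist(\ol M{}_n^\theta,\cP)\,d\theta\to0$.
\end{enumerate}
\end{lemma}

\begin{proof} (a) By covariance, the mean of the $k$th term in \eqref{5.1} is
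$\tau(F(k/n,H,S))$. So (a) follows from \eqref{4.5} for products $\phi(x)F_1(e,s)$, and then
for all $F$ by approximation.

(b) Covariance gives $M_n^{\theta-k\alpha}=T_{(k/n,0)}M_n^\theta$ exactly. Apply
Theorem~\ref{T4.2}, and the remark after it, to the slices $F(x,\cdot\,,\cdot)$, and add up
the $O(n)$ terms. This proves (b) with $T_{[w]}$ in place of $T_w$. The difference is
negligible by (a) and uniform continuity.

(c) Fix $\delta>0$ and let $I_i=\{k\mid i\delta<k/n\leq(i+1)\delta\}$. Then
$P_n^\theta=\sum_i\delta_{i\delta}\otimes\Xi_{n,I_i}^\theta$ lies in $\cP$. Let
$F\in C_c(\bbR^2)$. Replace $F(x,e)$ by $F(i\delta,e)$ on each strip. By (a), this changes
$\ol M{}_n^\theta(F)$ by an amount whose $L^1(d\theta)$ norm tends to $0$ with $\delta$,
uniformly in $n$. By Proposition~\ref{P3.1}, the result differs from $P_n^\theta(F)$ by a
quantity that tends to $0$ in measure. So
$\limsup_n\int d(\ol M{}_n^\theta,P_n^\theta)\,d\theta\to0$ as $\delta\downarrow0$.
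\end{proof}

\begin{lemma} \lb{L5.2} Let $n\to\infty$ along any sequence, and let
$\Omega_n\subset\bbT$ have measures bounded away from $0$. Along a subsequence, there are
$\theta_n\in\Omega_n$ and a measure $M$ so that $M_n^{\theta_n}\to M$ vaguely and
\begin{enumerate}
\item[{\rm(i)}] $M_n^{\theta_n+\pi_n(w)}(F)\to M(F\circ T_w)$ in $L^1_{\rm loc}(dw)$, for all
$F\in C_c(X)$.
\item[{\rm(ii)}] $M$ is a point measure carried by $\bbR^2\times\supp\sigma_E$.
\item[{\rm(iii)}] If $\ell_n\in\Lambda_n$ and $\ell_n\to\ell$, then $T_\ell M=M$.
\end{enumerate}
\end{lemma}

\begin{proof} By Lemma~\ref{L5.1}(a), the $M_n^\theta$ measure of each compact set has bounded
mean. The mean tends to $0$ if the set misses $\bbR^2\times\supp\sigma_E$. By (b) and (c), for
all $i$ and $l$, the functions
\[
\int_{\abs{w}\leq l}\bigl[\abs{M_n^{\theta+\pi_n(w)}(F_i)-M_n^\theta(F_i\circ T_w)}
+\dist(\ol M{}_n^{\theta+\pi_n(w)},\cP)\bigr]\,dw
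\]
also have means tending to $0$. Using countably many compact sets, we thus have a countable
list $h_{i,n}\geq0$ with means at most $C_i$, and a countable list $h'_{i,n}\geq0$ with means
tending to $0$. Apply Markov's inequality to $\sum2^{-i}h_{i,n}/(1+C_i)$ and to
$\sum2^{-i}\min(1,h'_{i,n})$. This gives $\theta_n\in\Omega_n$ at which each $h_{i,n}$ stays
bounded and each $h'_{i,n}$ tends to $0$.

Along a subsequence, $M_n^{\theta_n}$ has a vague limit $M$, carried by
$\bbR^2\times\supp\sigma_E$. Since $M_n^{\theta_n}(F\circ T_w)\to M(F\circ T_w)$ locally
uniformly in $w$, (i) holds for the $F_i$, and so for all $F$. The left side of (i) has period
$\ell_n$ and the limit is continuous in $w$. This proves (iii).

Along a further subsequence, for a.e.\ $w$, $M_n^{\theta_n+\pi_n(w)}\to T_wM$ and the distance
from its marginal to $\cP$ tends to $0$. So $\ol{T_wM}\in\cP$ for a.e.\ $w$ and, by continuity,
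for all $w$. Taking $w=0$, we see that $M$ lives on a locally finite family of segments
$\{(x,e)\}\times[-K,K]$. Taking $w=(0,1)$, we see that it has finite support on each segment.
For all but countably many $y$, the map $(x,e,s)\mapsto(x,e+sy)$ is then one-one on $\supp M$.
Taking $w=(0,y)$ for such a $y$, we see that the masses of $M$ are integers.
\end{proof}

Call a sequence of $n$'s {\it degenerate\/} if there are nonzero $\ell_n\in\Lambda_n$ with
$\ell_n\to0$. Call it {\it convergent\/} if $\Lambda_n$ has a basis that converges. The limit
vectors then span a lattice $\Lambda$ of covolume $1$, and we let $\cD$ be their parallelogram.
By Mahler's compactness criterion, every sequence has a subsequence of one of these two kinds.
Convergent sequences exist: if $p_l/q_l$ are the continued fraction approximants to $\alpha$ and
$n=q_l$, then the vectors \eqref{5.2} given by $(q_l,p_l)$ and $(q_{l-1},p_{l-1})$ are a basis
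with entries in $[-1,1]$.

\begin{proposition} \lb{P5.3} There are $m\geq0$ and nonzero $s_1,\dots,s_m$ with
\begin{equation} \lb{5.5}
\sigma_E=\sum_{j=1}^m\abs{s_j}^{-1}\delta_{s_j}
\end{equation}
For a convergent sequence, the measure $M$ of Lemma~\ref{L5.2} has the form
\begin{equation} \lb{5.6}
M=\sum_{j=1}^m\ \sum_{(u,y)\in\Lambda-w_j}\delta_{(u,s_jy,s_j)}
\end{equation}
for some $w_1,\dots,w_m\in\bbR^2$.
\end{proposition}

\begin{proof} Take a convergent sequence. Integrate Lemma~\ref{L5.2}(i) over the fundamental
parallelogram of $\Lambda_n$ and use Lemma~\ref{L5.1}(a). The result is
\begin{equation} \lb{5.7}
\int_\cD T_wM\,dw=dx\,de\,d\sigma_E(s)
\end{equation}
If $M$ had an atom at $(x_0,e_0,0)$, the left side would charge the plane $\{e=e_0\}$, and the
right side does not. So all atoms have $s\neq0$.

On each plane $\bbR^2\times\{s\}$ with $s\neq0$, the action $T$ is free and transitive. By
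Lemma~\ref{L5.2}(ii) and (iii), $M$ is therefore a sum of $\Lambda$-orbits as in \eqref{5.6},
perhaps infinitely many. An orbit with velocity $s$ contributes
$\abs{s}^{-1}dx\,de\,\delta_s$ to the left side of \eqref{5.7}. This proves \eqref{5.5}, and
$m\leq K\rho(E)<\infty$. Finally, \eqref{5.5} determines the $s_j$ and their multiplicities, so
they do not depend on the sequence.
\end{proof}

\begin{theorem} \lb{T5.4} There are $\theta_{j,n}\in\bbT$ so that, for all $F\in C_c(X)$, in
measure,
\begin{equation} \lb{5.8}
M_n^\theta(F)-\sum_{j=1}^m\widehat Q_n(\theta-\theta_{j,n},s_j)(F)\to0
\end{equation}
Along a degenerate sequence, both terms tend to $0$ in measure, for any choice of phases.
\end{theorem}

\begin{proof} We start with a degenerate sequence. Suppose $\abs{M_n^\theta(F)}\geq c>0$ on
sets $\Omega_n$ of measure at least $c$, for infinitely many $n$. Then Lemma~\ref{L5.2} gives
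$M\neq0$. We can suppose $\ell_n/\abs{\ell_n}\to v$. Each $tv$, $t\in\bbR$, is a limit of integer
multiples of $\ell_n$, so $T_{tv}M=M$. By \eqref{5.5}, the atoms of $M$ have $s\neq0$, so
$T_{tv}$ sweeps an atom along a line. This is impossible for a point measure. Thus,
$M_n^\theta(F)\to0$ in measure.

As for the model, $\widehat Q_n(\varphi,s)(F)\neq0$ requires a point of $\Lambda_n+(0,n\varphi)$
in a fixed disk. There are then at least $1/\abs{\ell_n}$ such points within distance $1$ of the
disk. Their mean number is bounded by \eqref{5.4}, so this happens on a set of $\varphi$ of
measure $O(\abs{\ell_n})$.

Now take a convergent sequence, and pass to a subsequence with $\theta_n$, $M$, and $w_j$ as
above. Put $\theta_{j,n}=\theta_n+\pi_n(w_j)$. At $\theta=\theta_n+\pi_n(w)$, the $j$th model
measure comes from $\Lambda_n+[w]-[w_j]$. So the sum in \eqref{5.8} tends to $M(F\circ T_w)$,
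locally uniformly in $w$. By Lemma~\ref{L5.2}(i), \eqref{5.8} holds along the subsequence.

Let $\delta_n$ be the infimum, over all phases, of the mean $d$-distance between the two measures
in \eqref{5.8}. We have shown that every sequence has a subsequence on which $\delta_n\to0$. So
$\delta_n\to0$. Choose phases that come within $1/n$ of the infimum. Then \eqref{5.8} holds for
the $F_i$ and, by Lemma~\ref{L5.1}(a) and \eqref{5.4}, for all $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.2}] By Lemma~\ref{L5.1}(a) and \eqref{5.4}, both measures
in \eqref{5.8} give small mean mass to the set where $e$ is bounded and $x$ lies in a short
interval. So if $L/n\to t\in(0,\infty)$, \eqref{5.8} extends to $F=\chi_{(0,L/n]}(x)f(e)$. With
Proposition~\ref{P3.1}, we obtain, in measure,
\begin{equation} \lb{5.9}
\Xi^\theta_{n,[1,L]}(f)-Q^\theta_{n,L}(f)\to0
\end{equation}
where
\[
Q_{n,L}^\theta=\sum_{j=1}^m\sum_{k=1}^L\sum_{p\in\bbZ}
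\delta_{s_jn(\theta+k\alpha-\theta_{j,n}-p)}
\]
The case $L=n$ is \eqref{1.5}. By (E3) and \eqref{5.5}, $\sum\abs{s_j}^{-1}=\rho(E)$ and
$\sum\sgn(s_j)=0$.
\end{proof}

\section{The Sum Rule for the Phases} \lb{s6}

To prove Theorem~\ref{T1.3}, we compare the number of zeros below $E$ with the number of visits
of the rotation to a union of arcs. The argument is related to gap labelling \cite{JM}. Besides
(E1)--(E4), $\gamma(E)>0$, and $m>0$, we suppose that for a.e.\ $\theta$, $E$ is not an
eigenvalue of any restriction of $J_\theta$ to an interval or a half-line. For each $\theta$,
there are only countably many such eigenvalues, so this holds for a.e.\ $E$. For a function $h$
on $\bbT$, write $h_L(\theta)=\sum_{k=1}^Lh(\theta+k\alpha)$.

\begin{lemma} \lb{L6.1} There is a measurable $h\colon\bbT\to\{0,1\}$ with $\int h=\kappa(E)$ so
that $h_L-N_L(\,\cdot\,,E)$ is bounded by $1$ a.e.\ and converges in measure as $L\to\infty$.
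\end{lemma}

\begin{proof} By Oseledets' theorem, for a.e.\ $\theta$, $J_\theta u=Eu$ has independent real
solutions $u^\pm$ that decay exponentially at $\pm\infty$. They are unique up to constants and,
by our choice of $E$, they vanish nowhere. Let $h(\theta)=1$ if $u_0^-u_1^->0$, and
$h(\theta)=0$ otherwise. By Sturm oscillation theory, $h_L$ is the number of eigenvalues below
$E$ of $J_{L;F}+c\langle\delta_1,\cdot\,\rangle\delta_1$, where $c=a_0u_0^-/u_1^-$. This is a rank
one perturbation. So with $g_L=(J_{L;F}-E)^{-1}(1,1)$, the difference $h_L-N_L$ is $-\sgn(c)$ if
$1+cg_L<0$, and is $0$ otherwise. By \eqref{2.1}, $\int h=\kappa(E)$.

We have $g_L=-\phi_1/(a_0\phi_0)$, where $\phi=u^+-(u^+_{L+1}/u^-_{L+1})u^-$. The vector
$(u^-_{L+1},u^-_L)$ grows exponentially, and its direction is stationary with nonzero first
component. So $u^+_{L+1}/u^-_{L+1}\to0$ in measure. Thus, $1+cg_L$ converges in measure to
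$1-u_0^-u_1^+/(u_1^-u_0^+)$, which is not zero.
\end{proof}

Pair each negative velocity $s_i$ with a positive one, $s_j$. Let $h^{(n)}$ be the sum, over the
pairs, of the characteristic functions of the positively oriented arcs from $\theta_{i,n}$ to
$\theta_{j,n}$. Put $g=h-h^{(n)}$, an integer-valued function that depends on $n$. Then
\begin{equation} \lb{6.1}
\beta_n\equiv\int g\,d\theta=\kappa(E)-\sum_j\sgn(s_j)\theta_{j,n}\pmod 1
\end{equation}

\begin{lemma} \lb{L6.2} If $L/n\to t\in(0,\infty)$ and $y_n$ is bounded, then
$g_L(\theta+y_n/n)=g_L(\theta)$ outside a set of measure $o(1)$.
\end{lemma}

\begin{proof} Let $\psi(e)=(1+e)\chi_{[-1,0)}(e)$, and write $\Xi$ and $Q$ for the two measures
in \eqref{5.9}. Then
\begin{equation} \lb{6.2}
g_L=[h_L-N_L]+[\Xi(\psi)-Q(\psi)]+[N_L-\Xi(\psi)]+[Q(\psi)-h_L^{(n)}]
\end{equation}
The first bracket converges in measure to a fixed function. The second tends to $0$ in measure:
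squeeze $\psi$ between continuous functions and use \eqref{5.9} and \eqref{5.4}. So the change in
these two brackets under any shift of $\theta$ by $o(1)$ tends to $0$ in measure.

Consider the other two at $\theta+y/n$ as functions of $y\in[-y_0,y_0]$, where
$y_0=\sup\abs{y_n}$. The points of $\Xi$ and $Q$ move with speed at most $K$. The third bracket is
the integral against $\Xi$ of $\chi_{(-\infty,0)}-\psi$, a Lipschitz function that is locally
constant off $[-1,0]$. In the fourth, the jumps cancel: when $\theta+k\alpha$ increases through
$\theta_{j,n}$, both terms jump by $-\sgn(s_j)$. So, if we ignore their values at the jumps, the
sum of these two brackets is Lipschitz in $y$ with constant at most
\[
K(\Xi^\theta+Q^\theta)([-1-Ky_0,1+Ky_0])
\]
This is bounded in probability, by \eqref{5.4} and \eqref{5.9}.

Given $\delta>0$, divide the path from $0$ to $y_n$ into a fixed large number of equal steps. For
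large $n$, outside a set of measure $\delta$, $g_L$ changes by less than $1$ in every step. Being
an integer, it does not change.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.3}] Let $s_1>0$. Replacing $\theta_{1,n}$ by
$\theta_{1,n}+\beta_n$ achieves \eqref{1.7}, and we must show that \eqref{5.8} survives. Along a
degenerate sequence, this is in Theorem~\ref{T5.4}. Along a convergent sequence, we will show that
$\beta_n=\pi_n(w_n)$ with $w_n=[w_n]\to0$. The replacement then applies $T_{-w_n}$ to one model
measure, which is harmless by \eqref{5.4} and uniform continuity.

After a change of basis, both limit vectors have positive first coordinate. Let
$\ell=(q/n,n(q\alpha-p))$ be either basis vector of $\Lambda_n$. Then $p$ and $q$ are coprime,
$q/n$ has a positive limit, and $q\alpha-p=O(1/n)$. Fix $w=(u,y)$ with $u>0$, and let
$k=\lfloor nu\rfloor$. We have
\[
g_q(\theta+k\alpha)-g_q(\theta)=g_k(\theta+q\alpha)-g_k(\theta)
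\]
Use Lemma~\ref{L6.2} with $L=k$ and with $L=q$. It shows that $g_q(\theta+\pi_n(w))=g_q(\theta)$
outside a set of measure $o(1)$. Integrating over $w$ in the fundamental parallelogram, we see
that $g_q(\theta')=g_q(\theta)$ outside a subset of $\bbT^2$ of measure $o(1)$. So $g_q$ equals a
single integer outside a set of measure $o(1)$.

Moreover, the essential oscillation of $g_q$ is bounded in $n$. For $h_q$, this follows from
Lemma~\ref{L6.1}, \eqref{2.3}, and \eqref{3.1}. For $h_q^{(n)}$, it holds because the points
$k\alpha$, $1\leq k\leq q$, are within $O(1/q)$ of the equally spaced points $kp/q$. Therefore,
\begin{equation} \lb{6.3}
\|q\beta_n\|_\bbT=\biggl\|\int g_q\,d\theta\biggr\|_\bbT\to0
\end{equation}

Let $w=(0,n\beta_n)$, so that $\pi_n(w)=\beta_n$ and $q\beta_n=\det(\ell,w)$. The two numbers
$\det(\ell,w)$ are, up to sign, the coordinates of $w$ in our basis. By \eqref{6.3}, $w$ is within
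$o(1)$ of a point of $\Lambda_n$. Subtracting that point gives $w_n$.
\end{proof}

\section{Counting the Lattices by the Acceleration} \lb{s7}

In this section, $a\equiv1$, $b$ is real analytic, and $E$ obeys (E1)--(E4) and is a Lebesgue
point of $\gamma$. We prove Theorem~\ref{T1.4} as two inequalities. Both start from
\begin{equation} \lb{7.1}
m=\int\abs{s}\,d\sigma_E(s)
\end{equation}
which follows from \eqref{5.5}. The first uses the Fuglede--Kadison determinant, $\Delta$; see the
Appendix.

\begin{proposition} \lb{P7.1} $2\omega(E)\leq m$.
\end{proposition}

\begin{proof} Let $A=J^{i\veps}-E$. Up to sign, the entries of the $n$-step transfer matrix at
$\theta+i\veps$ are determinants of restrictions, $A_I$, of $A_\theta$ to intervals $I$ that differ
from $[1,n]$ by at most two sites. For $\delta>0$,
\[
\f1n\log\abs{\det A_I}\leq\f{1}{2n}\tr\log(A_I^*A_I+\delta)\to\f12\,\tau(\log(A^*A+\delta))
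\]
by polynomial approximation and the ergodic theorem. Hence,
\begin{equation} \lb{7.2}
\gamma(E,\veps)\leq\log\Delta(J^{i\veps}-E)
\end{equation}
By \eqref{4.1}, for fixed $t$, in operator norm,
\[
e^{i\veps A_t}J^{i\veps}e^{-i\veps A_t}=J+i\veps S_t+O(\veps^2)
\]

Pick $c>0$ smaller than all the $\abs{s_j}$. Let $g(s)=s$ for $\abs{s}\geq c$, and $g(s)=c$
otherwise, so that $g(s)=s$ near $\supp\sigma_E$. The operator $B_\veps=J-E+i\veps g(S)$ is normal
and invertible, and it commutes with $J$. We have
\[
e^{i\veps A_t}(J^{i\veps}-E)e^{-i\veps A_t}=(1+Y)B_\veps
\]
where
\[
Y=[i\veps(S_t-g(S))+O(\veps^2)]B_\veps^{-1}
\]
So by \eqref{7.2}, \eqref{A.3}, and \eqref{A.4},
\begin{equation} \lb{7.3}
\gamma(E,\veps)\leq\tau(\log\abs{B_\veps})+\Rea\tau(Y)+\tfrac12\|Y\|_2^2
\end{equation}

We estimate the three terms. By the Thouless formula, $\tau(\log\abs{B_r})\to\gamma(E)$ as
$r\downarrow0$. By \eqref{4.5} and \eqref{7.1},
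\[
\f{d}{dr}\,\tau(\log\abs{B_r})=\tau\biggl(\f{rg(S)^2}{(J-E)^2+r^2g(S)^2}\biggr)\to\pi m
\]
So the first term is $\gamma(E)+\pi m\veps+o(\veps)$.

Next, $\|(J-E-i\veps)B_\veps^{-1}\|\leq C$, so $\|B_\veps^{-1}\|_2=O(\veps^{-1/2})$. By \eqref{4.2}
and \eqref{4.5},
\[
\Rea\tau(Y)=\tau\biggl(\f{\veps^2(S-g(S))g(S)}{(J-E)^2+\veps^2g(S)^2}\biggr)+O(\veps^{3/2})=o(\veps)
\]
Finally, $\|S-g(S)\|_E=0$ by \eqref{4.5}, so $\|Y\|_2^2\leq\veps(C\|S_t-S\|_E^2+o(1))$, with $C$
independent of $t$. Thus, \eqref{7.3} gives $2\pi\omega(E)\leq\pi m+C\|S_t-S\|_E^2$. Now use (E4).
\end{proof}

For the opposite inequality, we count zeros of $P_n$ in the variable $\theta$. The link between
such zeros and the acceleration is due to Han--Schlag \cite{HS}, building on \cite{GS08}. See
\cite{GJYZ} for an interpretation of $\omega$ through the dual operator.

\begin{proposition} \lb{P7.2} $m\leq2\omega(E)$.
\end{proposition}

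\begin{proof} Take a convergent sequence, with $\theta_n$ and $M$ as in Lemma~\ref{L5.2}. Two atoms
of $M$ with different velocities have equal $e$ coordinates under $T_{(u,y)}$ for exactly one $y$.
Pick $e_0$ outside the countable set of these common values. We claim that $e_0$ has a neighborhood
$U$ so that, for each $w$, all atoms of $T_wM$ with $x\in[0,1]$ and $e\in U$ have the same $(e,s)$.

Indeed, we may suppose $w\in\ol\cD$, so only finitely many atoms of $M$ are involved. If the claim
fails, one pair of atoms violates it along a sequence $w_l\to w$, with both $e$ coordinates tending
to $e_0$. By the choice of $e_0$, the two atoms have the same $s$. They then have the same $e$ for
every $w$, which is a contradiction.

Fix a nonzero real $f\in C_c^\infty(U)$ and put
\[
\xi(w)=(T_wM)(\chi_{(0,1]}(x)f(e))
\]
Then $\partial_y\xi=(T_wM)(\chi_{(0,1]}(x)\,sf'(e))$, and by the claim, there is no cancellation in
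this sum. So by \eqref{5.7} and \eqref{7.1},
\begin{equation} \lb{7.4}
\int_\cD\abs{\partial_y\xi}\,dw=m\int\abs{f'}\,de
\end{equation}
As in the proof of \eqref{5.9}, Lemma~\ref{L5.2}(i) and Proposition~\ref{P3.1} show that
$\Xi_n^{\theta_n+\pi_n(w)}(f)\to\xi(w)$ locally in measure. By Fatou's lemma, for $\delta>0$,
\begin{align*}
\int_\cD\abs{\xi(w+(0,\delta))-\xi(w)}\,dw
&\leq\liminf\int\abs{\Xi_n^{\theta+\delta/n}(f)-\Xi_n^\theta(f)}\,d\theta\\
&\leq\delta\liminf\f1n\int\abs{\partial_\theta\Xi_n^\theta(f)}\,d\theta
\end{align*}
Let $Z_n(x)$ be the number of $\theta\in\bbT$ with $P_n(x;\theta)=0$. The zeros $x_j^{(n)}(\theta)$
are simple and Lipschitz in $\theta$. Apply the area formula to each of them, let
$\delta\downarrow0$, and use \eqref{7.4}. We get
\begin{equation} \lb{7.5}
m\int\abs{f'}\,de\leq\liminf\f1n\int\abs{f'(e)}\,Z_n(E+e/n)\,de
\end{equation}

Put $\phi_n(x,\veps)=n^{-1}\int\log\abs{P_n(x;\theta+i\veps)}\,d\theta$. For real $x$, this is even
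and convex in $\veps$. By Jensen's formula, for all but finitely many real $x$,
\begin{equation} \lb{7.6}
\pi\veps\,n^{-1}Z_n(x)\leq\phi_n(x,\veps)-\phi_n(x,0)
\end{equation}
Since $P_n$ is an entry of the transfer matrix, subadditivity gives
\begin{equation} \lb{7.7}
\limsup_{n\to\infty}\,\sup_{e\in\supp f}\phi_n(E+e/n,\veps)\leq\gamma(E,\veps)
\end{equation}
Now $\phi_n(\,\cdot\,,0)$ is the logarithmic potential of the mean zero distribution, and $\gamma$ is
that of $\nu$. By \eqref{2.1}, their distribution functions differ by at most $1/n$. Since $\abs{f'}$
is Lipschitz, the function
\[
x\mapsto\int\abs{f'(e)}\log\abs{x-E-e/n}\,de
\]
has derivative bounded by $Cn/(1+n\abs{x-E})$, so its variation on bounded sets is $O(\log n)$. It
follows that
\begin{equation} \lb{7.8}
\int\abs{f'(e)}\,[\phi_n(E+e/n,0)-\gamma(E+e/n)]\,de=O\biggl(\f{\log n}{n}\biggr)
\end{equation}
As $E$ is a Lebesgue point of $\gamma$, \eqref{7.5}--\eqref{7.8} give
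$\pi\veps m\leq\gamma(E,\veps)-\gamma(E)$. Let $\veps\downarrow0$.
\end{proof}

\section{Consequences, Examples, and Questions} \lb{s8}

\noindent (a) {\it Clock behavior}. \ Lattices that move in opposite directions must collide, and
this rules out equal spacing.

\begin{proof}[Proof of Corollary~\ref{C1.6}{\rm(b)}] One direction is Theorem~\ref{T1.1}. Let
$\gamma(E)>0$ and $\rho(E)>0$. By Theorem~\ref{T1.2}, we can suppose $s_1>0>s_2$. If $n$ is a
continued fraction denominator, the points $k\alpha$, $1\leq k\leq n$, have gaps at most $2/n$. So
for every $\theta$, each of the first two measures in the sum in \eqref{1.5} has a point in $[-K,K]$.
Under $\theta\to\theta+y/n$, these two points meet in $[-K,K]$ at some $\abs{y}\leq2K/(s_1-s_2)$.

So for $0<\veps<1$, the model has two points in $[-K-1,K+1]$ within $\veps$ of each other, on a set
of $\theta$ of measure at least $c\veps$. By \eqref{1.5} for finitely many $f$, when $n$ is large,
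$\Xi_n^\theta$ has two points in a fixed interval within $3\veps$ of each other, on a set of measure
at least $c\veps/2$. For $3\veps<1/\rho(E)$, this contradicts clock behavior for a.e.\ $\theta$.
\end{proof}

\medskip
\noindent (b) {\it Even potentials}. \ A reflection symmetry fixes the two velocities.

\begin{proof}[Proof of Corollary~\ref{C1.5}] On the spectrum of the almost Mathieu operator with
$\abs{\lambda}>1$, $\gamma=\log\abs{\lambda}$ and $\omega=1$ \cite{Av}. So it suffices to prove the
last assertion. By Theorem~\ref{T1.4}, $m=2$.

Let $(Ru)_k=u_{-k}$. The map $A_\theta\mapsto RA_{-\theta}R$ is an automorphism of $\cA$ that
preserves $\tau$. It fixes $J$ and takes $J'$ to $-J'$, and so $S$ to $-S$. Thus, $\sigma_E$ is even,
and \eqref{1.6} gives $s_1=-s_2=2/\rho(E)$. By \eqref{1.7}, we can write
$\theta_{1,n}=t_n+\f12\kappa(E)$ and $\theta_{2,n}=t_n-\f12\kappa(E)$. At $\theta+t_n$, the model
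points, multiplied by $\rho(E)$, are
\[
n[\pm2(\theta+k\alpha-p)-\kappa(E)]
\]
Since $\rho(E)>0$, we have $0<\kappa(E)<1$. So for large $n$, those that lie in $\supp f$ are the
points in \eqref{1.9}.
\end{proof}

\medskip
\noindent (c) {\it Dependence on the frequency}. \ The frequency enters \eqref{1.4} only through the
lattice $\Lambda_n$. Let $q_l$ be the continued fraction denominators.

\begin{example} \lb{E8.1} If $\alpha$ is the golden mean and $n=q_l$, each $Q_n$ has two gap lengths,
in the golden ratio. So near a.e.\ energy in its spectrum, the zeros for the supercritical almost
Mathieu operator form two superposed Fibonacci tilings. \qed
\end{example}

\begin{example} \lb{E8.2} Suppose $q_{l+1}/q_l\to\infty$ along a subsequence. If $n=Lq_l$ with $L$
fixed, each $Q_n$ consists asymptotically of equally spaced clusters of $L$ coincident points. This
is the clustering noticed in \cite[Sect.~11]{LS}. If $n/q_l\to\infty$ and $n/q_{l+1}\to0$, the
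sequence is degenerate. For most $\theta$, there is then no zero within $O(1/n)$ of $E$, even when
$\rho(E)>0$. \qed
\end{example}

\medskip
\noindent (d) {\it A limit law for typical frequencies}. \ As these examples suggest, the law of
$\Xi_n^\theta$ keeps changing with $n$. On average, it has a universal limit. Let $\Lambda$ be a Haar
distributed lattice of covolume $1$. Given $\Lambda$, let $\xi_1,\xi_2$ be independent and uniform in
$\bbR^2/\Lambda$. Put
\begin{equation} \lb{8.1}
Z=\sum_{j=1,2}\ \sum_{\substack{(u,y)\in\Lambda+\xi_j\\0<u\leq1}}\delta_{s_jy}
\end{equation}
Each of the two summands is, up to scale, the process studied by Marklof \cite{Mar}.

\begin{theorem} \lb{T8.3} There is a set of $\alpha$ of full measure, not depending on $a$ and $b$,
for which the following holds. For a.e.\ $E$ with $\gamma(E)>0$ and $m=2$, and all $f\geq0$ in
$C_c(\bbR)$,
\begin{equation} \lb{8.2}
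\lim_{N\to\infty}\,\f{1}{\log N}\sum_{n=1}^N\f1n\int e^{-\Xi_n^\theta(f)}\,d\theta
=\bbE\bigl(e^{-Z(f)}\bigr)
\end{equation}
\end{theorem}

\begin{proof} Let $\Phi(\Lambda+\xi)$ be the mean of $e^{-Z(f)}$ given $\Lambda$ and
$\xi_1-\xi_2=\xi$. It is bounded and continuous on the space of affine lattices. Let
$g_t=\operatorname{diag}(t^{-1},t)$ and $s_1>0$. Adding $(u,0)$, with $-1/n<u\leq0$, to
$\Lambda_n+(0,n\varphi)$ does not change $Q_n$. If $u$ and $\theta$ are uniform, $(u,n\theta)$ is
uniform mod $\Lambda_n$. So by \eqref{1.5} and \eqref{1.7},
\[
\int e^{-\Xi_n^\theta(f)}\,d\theta=\Phi\bigl(g_n[\Lambda_1-(0,\kappa(E))]\bigr)+o(1)
\]

The flow $g_t$ is ergodic on the space of affine lattices, by the Mautner phenomenon \cite{Moo}. Its
expanding subgroup consists of the maps $(u,y)\mapsto(u,y+\alpha u-c)$, and these take $\bbZ^2$ to
$\Lambda_1-(0,c)$. Equidistribution of a forward orbit is preserved by $g_t$ and by the contracting
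subgroup. So by the theorems of Birkhoff and Fubini, for a.e.\ $\alpha$, the orbit of
$\Lambda_1-(0,c)$ is equidistributed in the time $\log t$ for a.e.\ $c$. Since $g_{n+1}g_n^{-1}\to1$,
integrals in $dt/t$ can be replaced by sums. Finally, $\kappa$ takes $\nu$ to Lebesgue measure on
$[0,1]$. So the exceptional $c$'s correspond to a set of $E$'s that is $\nu$-null, and hence Lebesgue
null in $\{\rho>0\}$.
\end{proof}

\medskip
\noindent (e) {\it A lower bound on the density of states}. \ By \eqref{1.6}, for a.e.\ $E$ with
$\gamma(E)>0$, either $\rho(E)=0$ or $\rho(E)\geq2/K$. For nonconstant analytic potentials,
Theorem~\ref{T1.4} sharpens this to
\begin{equation} \lb{8.3}
\rho(E)\geq\f{2\omega(E)}{\|b'\|_\infty}
\end{equation}
for every irrational $\alpha$. This is a counterpart of the Deift--Simon lower bound \cite{DS}, which
holds on $\{\gamma=0\}$. Note also that $m/2$ extends the acceleration, as an a.e.\ defined integer on
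$\{\gamma>0\}$, to Lipschitz potentials.

\medskip
\noindent (f) {\it What is left}.

\begin{oq} \lb{Q8.4} When $m\geq4$ and $\alpha$ is typical, are the relative phases equidistributed
subject only to \eqref{1.7} and to the symmetries of $a$ and $b$?
\end{oq}

\begin{oq} \lb{Q8.5} What is the fine structure of the zeros on the singular part of $\nu$, in
particular, for the almost Mathieu operator with $\abs{\lambda}=1$?
\end{oq}

\appendix
\section{Covariant Operators} \lb{App}

For readers who come from orthogonal polynomials, we summarize the standard facts used in
Sections~\ref{s4} and \ref{s7}.

\smallskip
\noindent {\bf (a) The trace}. \ $\cA$ consists of the measurable families $\{A_\theta\}$ of operators
on $\ell^2(\bbZ)$, modulo null sets, with $\|A\|\equiv\operatorname{ess\,sup}\|A_\theta\|<\infty$ and
\[
\langle\delta_k,A_{\theta+\alpha}\delta_l\rangle=\langle\delta_{k+1},A_\theta\delta_{l+1}\rangle
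\]
It is a finite von Neumann factor with trace
$\tau(A)=\int\langle\delta_0,A_\theta\delta_0\rangle\,d\theta$, and $\tau(f(J))=\int f\,d\nu$.
Expanding in matrix elements and shifting $\theta$ gives $\tau(AB)=\tau(BA)$. So $\|A^*\|_2=\|A\|_2$
and
\begin{equation} \lb{A.1}
\|AB\|_2\leq\min(\|A\|\,\|B\|_2,\ \|A\|_2\,\|B\|)
\end{equation}
The Schwarz inequality, first in $\ell^2$ and then in $\theta$, gives
\begin{equation} \lb{A.2}
\int\abs{\langle\delta_0,A_\theta B_\theta\delta_0\rangle}\,d\theta\leq\|A\|_2\,\|B\|_2
\end{equation}

\smallskip
\noindent {\bf (b) Approximation}. \ We have
$\|A\|_2^2=\sum_k\int\abs{\langle\delta_k,A_\theta\delta_0\rangle}^2\,d\theta$. So a Cauchy sequence
for $\|\cdot\|_2$ has a subsequence whose matrix elements converge a.e., and the balls
$\{\|A\|\leq K\}$ are complete in $\|\cdot\|_2$. The same formula shows that $\cA_0$, the families with
finitely many nonzero diagonals and entries continuous in $\theta$, is dense in $\|\cdot\|_2$.
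Translation, $A\mapsto A^h$, is an automorphism that preserves $\tau$, and for $B\in\cA_0$,
$\|B^h-B\|\to0$ as $h\to0$.

\smallskip
\noindent {\bf (c) The determinant}. \ For $A\in\cA$, define $\Delta(A)\geq0$ by
\[
\log\Delta(A)=\lim_{\delta\downarrow0}\,\tfrac12\,\tau(\log(A^*A+\delta))
\]
Fuglede and Kadison \cite{FK} proved that for all $A,B\in\cA$,
\begin{equation} \lb{A.3}
\Delta(AB)=\Delta(A)\Delta(B)
\end{equation}
Applying $\log x\leq x-1$ to $(1+Y)^*(1+Y)+\delta$, we also have
\begin{equation} \lb{A.4}
\log\Delta(1+Y)\leq\Rea\tau(Y)+\tfrac12\|Y\|_2^2
\end{equation}

\end{document}
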